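\documentclass[11pt]{article}
\usepackage[letterpaper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}{Problem}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vel}{vel}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Large deviations and unique limit shapes\\ for the dimer model in every dimension}
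\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2023, Chandgotia, Sheffield and Wolfram proved large deviation principles for the divergence-free flows that encode random domino tilings of $\Z^3$. They obtained a unique limit shape under a flexibility hypothesis on the boundary data, and asked whether uniqueness can fail without it. We show that it cannot, and we extend the theory to $\Z^d$ for every $d$. For every Lipschitz or piecewise smooth region, and every boundary value carried by at least one admissible flow, the soft boundary large deviation principle holds and its rate function has exactly one zero. We also prove the hard boundary principle under a weaker hypothesis, which allows the boundary data to freeze part of the region. The data need not extend outside the region.

The main new ingredient is a conservation law. At each point, the boundary data confine the flow to some face of the polytope of mean currents. We show that the difference of two admissible flows carries no current between the sets corresponding to different faces. We also give a patching theorem that works in all dimensions, and use it to prove that the entropy is strictly concave away from the edges of the polytope.
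\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

A \emph{dimer tiling} of a finite set $V\subset\Z^d$ is a perfect matching of the subgraph induced by $V$. Call even vertices white and odd vertices black, and view each dimer as an arrow from white to black. When the lattice is shrunk by a factor $n$, the arrows of a tiling $\tau$ form a vector-valued measure $f_\tau$. If the tiled sets approximate a region $R\subset\R^d$, then every limit of these measures is a divergence-free vector field on $R$ with values in
\[
\cO=\{s\in\R^d:|s_1|+\dots+|s_d|\le1\}.
\]
Such fields are called \emph{asymptotic flows}. The flux of one through $\partial R$ is its \emph{boundary value}, and $AF(R,b)$ denotes the asymptotic flows with boundary value $b$.

One expects the number of tilings with flow near $g$ to be about $\exp(n^d\Ent(g))$, where
\[
\Ent(g)=\int_R\ent(g(x))\,dx
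\]
and $\ent(s)$ is the largest specific entropy of an invariant measure on tilings with mean current $s$. A uniformly random tiling should then be close to a maximizer of $\Ent$. This paper proves the counting statement in all dimensions and shows that there is always exactly one maximizer.

\subsection{Background in two and three dimensions}

In the plane, a flow is the rotated gradient of a height function. The large deviation principle (LDP) is due to Cohn, Kenyon and Propp \cite{CKP}, and to Kuchumov \cite{Kuc} for multiply connected regions. Since $\ent$ vanishes on the edges of $\cO$, uniqueness of the maximizer does not follow from strict concavity alone. For this point see \cite{DS} and \cite[Proposition 7.10]{Gor}.

The closest earlier work is that of Chandgotia, Sheffield and Wolfram \cite{CSW}, who treated $\Z^3$ and piecewise smooth $R$. They distinguish two ways of imposing $b$. A \emph{soft} boundary condition allows all tilings that cover $R$ and have boundary value within a slowly shrinking distance of $b$. A \emph{hard} boundary condition fixes the set to be tiled. Assuming that $b$ extends to an asymptotic flow on a neighborhood of $R$, they prove the soft boundary LDP. They prove the hard boundary LDP when, in addition, $(R,b)$ is \emph{flexible}: near each interior point, some flow in $AF(R,b)$ stays away from $\partial\cO$. They show that the maximizer is unique when $(R,b)$ is \emph{semi-flexible}: near each interior point, some flow avoids the edges of $\cO$. Whether uniqueness can fail in the remaining, \emph{rigid}, case is \cite[Problem 9.0.7]{CSW}. They also expected the LDPs to extend to higher dimensions.

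Two related models have variational principles in every dimension. Kenyon and Wolfram \cite{KW} treat $N$-fold dimer covers in the limit $N\to\infty$, where the surface tension is the Legendre dual of an explicit function and is strictly convex everywhere. Lammers \cite{Lam} studies a generalization of lozenge tilings that has a height function. Neither covers ordinary dimers on $\Z^d$ for $d\ge3$.

\subsection{Main results and methods}

We work with \emph{almost Lipschitz} regions (Definition~\ref{def:region}), a class containing the Lipschitz and the piecewise smooth ones. For almost every $x\in R$ there is a smallest face $F(x)$ of $\cO$, possibly $\cO$ itself, to which the boundary value confines the flow at $x$ (Lemma~\ref{lem:face}). We call $(R,b)$ \emph{slab-free} if, for almost every $x$, the face $F(x)$ is a vertex, an edge, or all of $\cO$. Flexible pairs are slab-free, since for them $F(x)=\cO$.

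\begin{thm}[See Theorems \ref{thm:unique}, \ref{thm:sb} and \ref{thm:hb}]\label{thm:main}
Let $d\ge2$, let $R\subset\R^d$ be almost Lipschitz, and let $b$ be the boundary value of an asymptotic flow. Put $I_b=\max_{AF(R,b)}\Ent-\Ent$ on $AF(R,b)$, and $I_b=\infty$ elsewhere.
\begin{enumerate}
\item[(i)] Uniformly random tilings with soft boundary condition $b$ satisfy an LDP with speed $n^d$ and good rate function $I_b$.
\item[(ii)] The function $I_b$ vanishes at exactly one flow.
\item[(iii)] If $(R,b)$ is slab-free, the same LDP holds for uniformly random tilings of any tileable sets that approximate $R$ and have boundary values converging to $b$.
\end{enumerate}
\end{thm}

Part (ii) answers \cite[Problem 9.0.7]{CSW}. The hypothesis in (iii) cannot be dropped, by \cite[Example 8.2.6]{CSW}. Each of the three parts is new already for $d=3$, as the following table shows.

\begin{center}
\begin{tabular}{|l|c|c|}
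\hline
 & \cite{CSW} & Theorem \ref{thm:main}\\ \hline
lattice & $\Z^3$ & $\Z^d$, every $d\geq 2$\\ \hline
region & piecewise smooth & almost Lipschitz\\ \hline
soft boundary LDP & $b$ extendable outside $R$ & every $b$\\ \hline
unique limit shape & semi-flexible & every $b$\\ \hline
hard boundary LDP & flexible and extendable & slab-free\\ \hline
\end{tabular}
\end{center}

We prove all results for a larger family of lattices, which includes the diamond and body-centered cubic lattices (Section~\ref{sec:lattice}). The proof of (ii) rests on two further theorems.

\begin{thm}[See Theorem \ref{thm:concave}]
In every dimension, $\ent$ is affine on a nondegenerate segment only if that segment lies in an edge of $\cO$.
\end{thm}

\begin{thm}[See Theorem \ref{thm:conserve} and Corollary \ref{cor:edges}]
Let $g,g'\in AF(R,b)$ and let $F$ be a face of $\cO$. Then $(g-g')\one_{\{F(x)=F\}}$ is divergence-free in the interior of $R$. If $F$ is an edge, this field is zero.
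\end{thm}

The second of these is the main new idea. By max-flow min-cut duality, in the continuum form going back to Strang \cite{Str}, one expects $F(x)$ to be the face exposed by the gradient of a potential $\phi$. We have only approximate potentials, with no bound on their gradients. We therefore work with bounded monotone functions of $\phi(x+a)-\phi(x)$. These turn out to be almost constant along $g-g'$, and finitely many of them determine $F(x)$. The method combines difference quotients, as in elliptic regularity, with truncation in the spirit of DiPerna and Lions \cite{DL}.

Several other ideas come from \cite{CSW}: the flow formulation, the use of Hall's theorem for patching, and chain swapping, which adapts Sheffield's cluster swapping \cite{She}. Our patching proof differs from theirs. It works with fractional tilings, and replaces the geometry of discrete surfaces in $\Z^3$ by compactness in $BV$ and a version of De Giorgi's density estimate. The perturbation that moves a maximizer off the edges of $\cO$ is Gorin's \cite{Gor}, as adapted in \cite{CSW}. We do not use any theorem of \cite{CSW} in the proofs.

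\subsection{Outline of paper}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:patch} proves the patching theorem, and Section~\ref{sec:entropy} uses it to prove strict concavity. Section~\ref{sec:forced} proves the conservation law and uniqueness of the maximizer. The proof of the conservation law is independent of Sections~\ref{sec:patch} and~\ref{sec:entropy}. Section~\ref{sec:ldp} proves the two LDPs, and Section~\ref{sec:open} lists some open problems.

\section{Preliminaries}\label{sec:prelim}

Throughout, $c$ and $C$ are positive constants that may change from line to line. Unless we say otherwise, they depend only on the lattice and the region. Standard facts about $BV$ functions can be found in \cite{AFP}, and those about matchings and network flows in \cite{Sch}.

\subsection{Tilings and discrete vector fields}\label{sec:lattice}

Let $d\ge2$ and let $S\subset\R^d$ be a finite set of \emph{steps} with $\sum_{\eta\in S}\eta=0$. We assume that $S-S$ generates a lattice $\Lambda$ of rank $d$, and that every step is a vertex of the polytope $\cO=\operatorname{conv}(S)$. Note that $0\in\Int\cO$. Let $\Gamma$ be the bipartite graph whose white vertices are $\Lambda$, whose black vertices are a disjoint copy of $\Lambda+S$, and whose edges join $w$ to $w+\eta$ for $\eta\in S$. It is connected. Lattices of this kind also appear in \cite{KW,Eli}.

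The vertices of the cross-polytope give the cubic lattice $\Z^d$. The vertices of a simplex give the honeycomb and diamond lattices, and those of a cube give the body-centered cubic lattice. Our statements transform naturally under linear maps, so \emph{we assume from now on that $\Lambda=\Z^d$}. For general $\Lambda$, one multiplies the flows below by the covolume of $\Lambda$ and measures entropy per unit volume.

Let $\Gamma_n=\frac1n\Gamma$. An edge $e$ has a white end $e^-$, a black end $e^+$, and a step $\eta_e=n(e^+-e^-)$. For a function $k$ on edges, we write $k(v)=\sum_{e\ni v}k_e$ for a vertex $v$, and $k(A)=\sum_{e\in A}k_e$ for a set of edges $A$. The \emph{flow} of $k$ is the measure
\[
f_k=n^{-d}\sum_e k_e\,\eta_e\,\delta_{e^-}.
\]
Matchings are identified with their indicator functions. The constant function $\bar\omega=1/|S|$ has zero flow. We use the distance
\[
d_W(f,f')=\sup\Big\{\int\varphi\cdot d(f-f'):\ |\varphi|\le1,\ \operatorname{Lip}\varphi\le1\Big\}.
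\]
Vector measures with a fixed bound on their support and mass form a compact space under $d_W$, and on this space $d_W$ metrizes weak convergence.

The \emph{boundary value} of a vector measure $f$ is the distribution $\partial f(\varphi)=\int\nabla\varphi\cdot df$. We measure boundary values in the norm $\|\cdot\|_*$ dual to $C^2$, so that $\|\partial f-\partial f'\|_*\le Cd_W(f,f')$.

Let $\sigma=1$ on black vertices and $\sigma=-1$ on white ones, and put $\nabla_eu=u(e^+)-u(e^-)$. When the sums are finite,
\begin{equation}\label{eq:parts}
\sum_ek_e\nabla_eu=\sum_v\sigma(v)u(v)k(v).
\end{equation}
For $k$ uniformly bounded and supported in a fixed bounded set, Taylor's formula then gives
\begin{equation}\label{eq:taylor}
\partial f_k(\varphi)=n^{1-d}\sum_v\sigma(v)\varphi(v)k(v)+O(\|\varphi\|_{C^2}/n).
\end{equation}

Let $V$ be a finite set of vertices. A \emph{tiling} of $V$ is a perfect matching of the induced subgraph. A \emph{free-boundary tiling} of $V$ is a matching that covers $V$ and uses only edges meeting $V$. A \emph{fractional tiling} of $V$ is a function $\omega\ge0$, supported on the edges meeting $V$, with $\omega(v)=1$ on $V$ and $\omega(v)\le1$ elsewhere. Since $\Gamma$ is bipartite, \emph{every fractional tiling is a convex combination of free-boundary tilings}. On an edge where $\omega$ equals $0$ or $1$, all the tilings in such a combination agree with $\omega$.

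\subsection{Regions and asymptotic flows}

\begin{definition}\label{def:region}
An \emph{almost Lipschitz region} is the closure $R$ of a bounded open set $U$ such that $\mathcal H^{d-1}(\partial U)<\infty$ and the following holds. There is a closed set $Z\subset\partial U$ with $\mathcal H^{d-1}(Z)=0$ such that, near each point of $\partial U\setminus Z$, the set $U$ is the strict subgraph of a Lipschitz function in suitable orthogonal coordinates.
\end{definition}

For a piecewise smooth region, $Z$ is the union of the seams between the smooth pieces.

We will use two families of cutoffs. Let $Y$ be compact and cover it by finitely many small balls. Multiplying the corresponding cutoffs gives a smooth $\zeta:\R^d\to[0,1]$ that vanishes near $Y$, equals $1$ outside the $\eps$-neighborhood of $Y$, and satisfies $\int|\nabla\zeta|\le C(\mathcal H^{d-1}(Y)+\eps)$. We denote the cutoff for $Y=Z$ by $\zeta_\eps$. We denote the cutoff for $Y=\partial U$, multiplied by $\one_U$, by $\chi_\eps\in C_c^\infty(U)$. Thus for $\eps\le1$,
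\begin{equation}\label{eq:cutoffs}
\int|\nabla\zeta_\eps|\le C\eps,\qquad\int|\nabla\chi_\eps|\le C.
\end{equation}

An \emph{asymptotic flow} is a measurable $g:\R^d\to\cO$ that vanishes outside $U$ and is divergence-free in $U$ as a distribution. We write $AF(R)$ for the set of these, and $AF(R,b)$ for those with $\partial g=b$. Both sets are convex and compact under $d_W$. We always assume that $AF(R,b)$ is nonempty. The difference of two elements of $AF(R,b)$ is divergence-free on all of $\R^d$.

A \emph{discretization} of $R$ is a sequence of finite vertex sets $V_n\subset\Gamma_n$ such that $\max_{v\in V_n}\dist(v,R)\to0$ and, for each compact $D\subset U$, all vertices in $D$ belong to $V_n$ when $n$ is large. If $\omega^n$ is a fractional tiling of $V_n$, then every subsequential limit of $f_{\omega^n}$ lies in $AF(R)$. Indeed, each white vertex carries a mass in $n^{-d}\cO$, and the limit is divergence-free in $U$ by \eqref{eq:taylor} applied to $\omega^n-\bar\omega$.

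\begin{lemma}\label{lem:noflux}
Let $q=g-g'$ with $g,g'\in AF(R,b)$, and let $u\in BV(U)$ be bounded. Then $\int u\,q\cdot\nabla\chi_\eps\to0$ as $\eps\to0$.
\end{lemma}

\begin{proof}
We first claim that $\int_Uq\cdot\nabla u=0$ for bounded $u\in W^{1,1}(U)$. This holds if $u$ is the restriction of a test function on $\R^d$, and such restrictions approximate $u$ in $W^{1,1}(U)$. To see the latter, note that $\zeta_\eps u\to u$ by \eqref{eq:cutoffs}, and approximate $\zeta_\eps u$ in the usual way, using a partition of unity and translations in the Lipschitz charts.

Applying the claim to $(1-\chi_\eps)u$ gives
\[
\Big|\int u\,q\cdot\nabla\chi_\eps\Big|\le\|q\|_\infty\int_U(1-\chi_\eps)\,d|Du|.
\]
This inequality extends to bounded $u\in BV(U)$, by choosing bounded $u_j\in W^{1,1}(U)$ with $u_j\to u$ in $L^1$ and $\int_U|\nabla u_j|\to|Du|(U)$. Its right side tends to zero with $\eps$.
\end{proof}

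\subsection{Measures, mean currents and entropy}

Recording the step at each white vertex identifies the perfect matchings of $\Gamma$ with a subshift of finite type $\Omega\subset S^{\Z^d}$. For an invariant probability measure $\mu$, the \emph{mean current} $s(\mu)\in\cO$ is the expected step at the origin, and $h(\mu)$ is the specific entropy per white vertex. The function $h$ is affine, upper semicontinuous, and equal to its average over ergodic components \cite{Kel}. Define
\[
\ent(s)=\max\{h(\mu):\mu\text{ invariant on }\Omega,\ s(\mu)=s\},\qquad s\in\cO.
\]
Mixtures of the tilings with constant step show that every $s\in\cO$ occurs. The function $\ent$ is nonnegative, concave and upper semicontinuous. Since its domain is a polytope, it is continuous \cite{GKR}. Hence $\Ent(g)=\int_U\ent(g)$ is concave and $L^1$-continuous on $AF(R)$. By Mazur's lemma it is upper semicontinuous for $d_W$.

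We need the following form of the Lanford--Ruelle theorem.

\begin{thm}[{\cite{LR}, \cite[Theorem 4.2]{Rue}}]\label{thm:LR}
Let $Y$ be a $\Z^d$ subshift of finite type, and let $\Phi$ be a function of the symbol at the origin. An invariant measure $\mu$ on $Y$ that maximizes $h(\mu)+\int\Phi\,d\mu$ is a Gibbs measure for $\Phi$. In particular, if $\mu(Y_0)=1$, then for $\mu$-almost every $y$, every element of $Y$ that differs from $y$ at finitely many sites lies in $Y_0$.
\end{thm}

\section{Patching}\label{sec:patch}

In this section we show that, away from the obstructions imposed by $b$, the interior of a tiling can be replaced by almost all of any other tiling with the same limiting boundary value. It is enough to do this fractionally, because fractional tilings are averages of genuine ones.

\subsection{Statement of the patching theorem}

An \emph{approximate tiling} is a sequence of edge functions $\psi^n\ge0$ on $\Gamma_n$ such that
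\[
\max_{v\in D}|\psi^n(v)-1|=o(1/n)\qquad\text{for every compact }D\subset U.
\]
It \emph{converges to} $g$ if $f_{\psi^n}\to g$ when tested against continuous functions with compact support in $U$.

For $s\in\Int\cO$, let $p(s)$ be the unique probability vector on $S$ with mean $s$ of the form $p_\eta\propto e^{\theta\cdot\eta}$. It depends smoothly on $s$. Given a smooth field $g$ with values in $\Int\cO$, put $\psi[g]_e=p_{\eta_e}(g(e^-))$. Then $\psi[g](v)=1$ at white vertices. At black vertices, locally uniformly,
\begin{equation}\label{eq:disc}
\psi[g](v)=\sum_{\eta\in S}p_\eta\big(g(v-\eta/n)\big)=1-\tfrac1n\dv g(v)+O_g(n^{-2}).
\end{equation}

\begin{lemma}\label{lem:approx}
Every $g\in AF(R)$ is the limit of an approximate tiling.
\end{lemma}

\begin{proof}
Apply \eqref{eq:disc} to $(1-\eps)$ times the mollification of $g$ at scale $\eps$, and let $\eps\to0$ sufficiently slowly with $n$.
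\end{proof}

Let $c_0>0$ be a small constant depending only on $\Gamma$, to be fixed in Section~\ref{sec:patchproof}. Call a ball $B(x_0,r)$ with closure in $U$ \emph{good} if there are $g_0\in AF(R,b)$ and $s\in\Int\cO$ with
\begin{equation}\label{eq:good}
\int_{B(x_0,r)}|g_0-s|\le c_0\dist(s,\partial\cO)\,r^d.
\end{equation}
Let $U_b$ be the union of the balls $B(x_0,r/4)$ over all good $B(x_0,r)$. This is an open set. For each $g_0\in AF(R,b)$, it contains almost every point at which $g_0\in\Int\cO$, by Lebesgue's differentiation theorem.

\begin{thm}[patching theorem]\label{thm:patch}
Let $(V_n)$ be a discretization of $R$, and let $\omega^n$ be fractional tilings of $V_n$ with $\partial f_{\omega^n}\to b$. Let $\psi^n$ be an approximate tiling converging to a flow in $AF(R,b)$. Then there are fractional tilings $\tilde\omega^n$ of $V_n$, equal to $\omega^n$ on every edge not contained in $V_n$, such that
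\[
\sum_{e:\,e^+\in D}|\tilde\omega^n_e-\psi^n_e|=o(n^d)\qquad\text{for every compact }D\subset U_b.
\]
The same holds if $n$ runs along a subsequence.
\end{thm}

Let $Q_L$ be the set of vertices of $\Gamma$ in $[0,L)^d$. We say that a fractional tiling of $Q_L$ is \emph{$\delta$-close to $s$} if, after rescaling by $1/L$, its flow is within distance $\delta$ of $s\one_{[0,1]^d}$. We use the same language for translates of $Q_L$.

\begin{cor}\label{cor:box}
For $s\in\Int\cO$ and $\eps>0$ there is $\delta=\delta(s,\eps)\in(0,\eps)$ with the following property. If $L>1/\delta$ and the fractional tilings $\omega,\psi$ of $Q_L$ are $\delta$-close to $s$, then some fractional tiling $\tilde\omega$ of $Q_L$ equals $\omega$ on every edge not contained in $Q_L$ and satisfies $\sum_e|\tilde\omega_e-\psi_e|\le\eps L^d$.
\end{cor}

\begin{proof}
A sequence of counterexamples with $\delta\to0$ would contradict Theorem~\ref{thm:patch} for the unit cube and the boundary value of the constant flow $s$. In that case $U_b=U$.
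\end{proof}

\subsection{Hall sets and a discrete isoperimetric estimate}

Let $V$ be a finite vertex set. A \emph{Hall set} is a subset $H\subset V$ that contains every neighbor in $V$ of each of its white vertices. Let $\partial H$ be the set of edges contained in $V$ with exactly one end in $H$. That end is always black. For a set $D$, we write $\partial H\cap D$ for the edges of $\partial H$ whose black end is in $D$.

\begin{lemma}\label{lem:hall}
Let $\omega$ be a fractional tiling of $V$, and let $l\ge0$ be supported on the edges contained in $V$. If $\omega(\partial H)\ge l(\partial H)$ for every Hall set $H$, then some fractional tiling $\tilde\omega\ge l$ of $V$ equals $\omega$ on every edge not contained in $V$.
\end{lemma}

\begin{proof}
By Hoffman's circulation theorem \cite[Theorem 11.2]{Sch}, a finite directed graph has a circulation $k\ge l'$ provided that, for each vertex set that no arc leaves, the sum of $l'$ over the entering arcs is at most zero. Orient the edges in $V$ from white to black, take $l'=l-\omega$, and put $\tilde\omega=\omega+k$.
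\end{proof}

Let $H$ be a Hall set, and let $\chi$ be a function on vertices whose support, together with its neighbors, lies in $V$. On that enlarged support, let $u$ be $\one_H$ minus a function that is constant on each connected component. Since $\nabla_e(\chi u)=\chi(e^+)\nabla_eu+u(e^-)\nabla_e\chi$, identity \eqref{eq:parts} gives, for any edge function $k$,
\begin{equation}\label{eq:cut}
\sum_{e\in\partial H}\chi(e^+)k_e=-\sum_eu(e^-)k_e\nabla_e\chi+\sum_v\sigma(v)\chi(v)u(v)k(v).
\end{equation}

The next lemma is a discrete density estimate. Its point is that the constant in the second inequality is close to $1$.

\begin{lemma}\label{lem:shell}
For each $\gamma\in(0,1]$ there is $c_\gamma\in(0,1]$, depending only on $\gamma$ and $\Gamma$, such that the following holds. Let $\omega$ be a fractional tiling of $V$, let $H$ be a Hall set, and put $E=\omega(\partial H)$. Let $D_j$ be the $j$-neighborhood in the graph of a vertex set $D_0$, and suppose that $D_{m+1}\subset V$ for some $m\ge2$. Let $u$ equal either $\one_H$ or $\one_H-1$ on each component of $D_{m+1}$, and put $a_j=\#\{v\in D_j:u(v)\ne0\}$.

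If $a_m<c_\gamma m^d$, then
\[
a_0\le CE^{d/(d-1)}\qquad\text{and}\qquad\psi(\partial H\cap D_0)\le(1+3\gamma+C\iota m)E
\]
for every edge function $\psi\ge0$ with $|\psi(v)-1|\le\iota\le1$ on $D_m$.
\end{lemma}

\begin{proof}
For $1\le j<m$, apply \eqref{eq:cut} with $\chi=\one_{D_j}$ and $k=\psi-\omega$. An edge with $\nabla_e\chi\ne0$ has both ends in $D_{j+1}\setminus D_{j-1}$, so
\begin{equation}\label{eq:shell}
\psi(\partial H\cap D_j)\le E+3(a_{j+1}-a_{j-1})+\iota a_j.
\end{equation}
With $\psi=\bar\omega$ and $\iota=0$, this bounds the number of edges in $\partial H\cap D_j$. An edge leaving the set $\{v\in D_j:u(v)\ne0\}$ either belongs to $\partial H\cap D_j$ or leaves it from a vertex of $D_j\setminus D_{j-1}$. The graph $\Gamma$ is quasi-isometric to $\Z^d$, so the isoperimetric inequality gives
\begin{equation}\label{eq:iso}
a_j^{(d-1)/d}\le C(E+a_{j+1}-a_{j-1}).
\end{equation}

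Suppose that $a_{j+1}-a_{j-1}>\gamma E$ for all $1\le j<m$. Then $a_2\ge1$ and $a_{j+1}-a_{j-1}\ge c\gamma\,a_{j-1}^{(d-1)/d}$. So $a_j^{1/d}$ grows at least linearly, and $a_m\ge c_\gamma m^d$ for a suitable $c_\gamma$. This is excluded, so some $j$ has $a_{j+1}-a_{j-1}\le\gamma E$.

For that $j$, \eqref{eq:iso} gives $a_j^{(d-1)/d}\le CE$, which implies the first inequality. Since $a_j^{1/d}\le m$, it also gives $a_j\le CmE$. The second inequality now follows from \eqref{eq:shell}.
\end{proof}

\subsection{Proof of the patching theorem}\label{sec:patchproof}

\begin{proof}[Proof of Theorem \ref{thm:patch}]
Fix a compact $D\subset U_b$ and $\eps\in(0,1)$. It suffices to find, for large $n$, a fractional tiling $\tilde\omega^n$ with the required values on the edges not contained in $V_n$, and with $\tilde\omega^n_e\ge(1-\eps)\psi^n_e$ whenever $e^+\in D$. Indeed, this gives $\sum_{e\ni v}|\tilde\omega^n_e-\psi^n_e|\le2\eps+o(1)$ at each black $v\in D$, and a diagonal argument finishes the proof.

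Suppose that this fails along a subsequence. By Lemma~\ref{lem:hall} there are Hall sets $H_n\subset V_n$ with
\begin{equation}\label{eq:violate}
E_n:=\omega^n(\partial H_n)<(1-\eps)\,\psi^n(\partial H_n\cap D).
\end{equation}
Passing to a further subsequence, we may assume that $f_{\omega^n}\to g'\in AF(R,b)$.

\emph{Step 1: a limiting set of finite perimeter.} Let $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$, and let $\hat\psi^n$ be any approximate tiling. Identity \eqref{eq:cut}, with $u=\one_{H_n}$ and $k=\hat\psi^n-\omega^n$, gives
\begin{equation}\label{eq:macro}
n^{1-d}\sum_{e\in\partial H_n}\chi(e^+)\hat\psi^n_e\le n^{1-d}E_n-\int_{H_n}\nabla\chi\cdot d(f_{\hat\psi^n}-f_{\omega^n})+o(1).
\end{equation}
The integral is at most $C\int|\nabla\chi|+o(1)$ in absolute value. Take $\hat\psi^n=\psi^n$ and $\chi=1$ on $D$. Together with \eqref{eq:violate}, this shows that $E_n=O(n^{d-1})$. Next take $\hat\psi^n=\bar\omega$ and use the cutoffs in \eqref{eq:cutoffs}. This shows that $\limsup n^{1-d}|\partial H_n\cap D'|$ is bounded, uniformly over compact sets $D'\subset U$.

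Let $\hat H_n$ be the union of the cubes $w+[0,1/n)^d$ over white $w\in H_n$. White vertices whose cubes are adjacent are joined by a path of bounded length in $\Gamma_n$. So the perimeter of $\hat H_n$ in a compact subset of $U$ is at most $Cn^{1-d}$ times the number of nearby edges of $\partial H_n$. By compactness in $BV$, along a subsequence $\one_{\hat H_n}\to\one_H$ in $L^1(U)$ for some $H$ with $\one_H\in BV(U)$.

\emph{Step 2: the cuts are nearly tight.} Suppose that $\hat\psi^n$ converges to $\hat g\in AF(R,b)$. Spread over the small cubes, the flows in \eqref{eq:macro} have bounded densities and converge weakly, while $\one_{\hat H_n}$ converges strongly. So the integral in \eqref{eq:macro} tends to $\int_H\nabla\chi\cdot(\hat g-g')$. By Lemma~\ref{lem:noflux}, we can make this limit arbitrarily small while keeping $\chi=1$ on a given compact set $D'\subset U$. Hence
\[
\hat\psi^n(\partial H_n\cap D')\le E_n+o(n^{d-1}).
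\]
Taking $\hat\psi^n=\psi^n$ and using \eqref{eq:violate} again, we get $E_n=o(n^{d-1})$. Therefore
\begin{equation}\label{eq:tight}
\hat\psi^n(\partial H_n\cap D')=o(n^{d-1})
\end{equation}
for every such $\hat\psi^n$ and $D'$.

\emph{Step 3: $\one_H$ is locally constant on $U_b$.} Let $B=B(x_0,r)$ be good, with $g_0$ and $s$ as in \eqref{eq:good}, and put $\kappa=\dist(s,\partial\cO)$. Since $s\in(1-c\kappa)\cO$, there is a probability vector on $S$ with mean $s$ and all entries at least $c\kappa/|S|$. It defines a translation-invariant edge function $\omega^s$ with all vertex sums equal to $1$. Let $\hat\psi^n$ converge to $g_0$ (Lemma~\ref{lem:approx}).

Apply \eqref{eq:cut} with $k=\omega^s-\hat\psi^n$ and with $\chi\in C^\infty_c(B)$ equal to $1$ on $B(x_0,2r/3)$, where $0\le\chi\le1$ and $|\nabla\chi|\le C/r$. By \eqref{eq:tight} and \eqref{eq:good},
\[
c\kappa\limsup_n n^{1-d}|\partial H_n\cap B(x_0,2r/3)|\le\frac Cr\int_B|g_0-s|\le Cc_0\kappa\,r^{d-1}.
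\]
So $H$ has perimeter at most $Cc_0r^{d-1}$ in $B(x_0,r/2)$. By the relative isoperimetric inequality, either $H$ or its complement has volume at most $Cc_0r^d$ in that ball. The constants in this step depend only on $\Gamma$.

Accordingly take $u=\one_{H_n}$ or $u=\one_{H_n}-1$. Let $D_0$ be the set of vertices in $B(x_0,r/4)$, and take $m=\lfloor crn\rfloor$ so that $D_{m+1}\subset B(x_0,r/3)$. All but $O(n^{d-1})$ black vertices there have the same value of $u$ as their white neighbors. Hence $a_m\le(Cc_0r^d+o(1))n^d$. We now fix $c_0$ so small that Lemma~\ref{lem:shell} applies with $\gamma=1$. It gives $a_0\le CE_n^{d/(d-1)}=o(n^d)$. Thus $\one_H$ is almost everywhere constant on $B(x_0,r/4)$.

\emph{Step 4: the contradiction.} Choose the representative of $\one_H$ that is locally constant on $U_b$, and put $u=\one_{H_n}-\one_H$. Let $D_0$ be the set of vertices in $D$. Take $m=\lfloor\delta n\rfloor$, with $\delta>0$ so small that $D_{m+1}$ stays in a fixed compact subset of $U_b$. Then $a_m=o(n^d)$, so Lemma~\ref{lem:shell} applies with any fixed $\gamma$ and with $\iota=o(1/n)$. It gives
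\[
\psi^n(\partial H_n\cap D)\le(1+3\gamma+o(1))E_n.
\]
For $3\gamma<\eps$ this contradicts \eqref{eq:violate}.
\end{proof}

\section{Properties of entropy}\label{sec:entropy}

We first reduce $\ent$ on a face of $\cO$ to the entropy of a lower-dimensional lattice. We then prove strict concavity by induction on the dimension, and deduce the estimates for boxes that are needed in Section~\ref{sec:ldp}.

\subsection{Boundary mean currents}

Let $S'\subset S$. The edges with steps in $S'$ form disjoint copies of the graph built from $S'$, one for each coset of the lattice generated by $S'-S'$. (Translating $S'$ so that its sum is zero does not change that graph, and only shifts mean currents.) Let $\ent_{S'}$ be the entropy per white vertex of that graph, as a function on $\operatorname{conv}(S')$. Placing independent samples on the copies shows that $\ent\ge\ent_{S'}$.

If $S'=S\cap F$ for a face $F$, then a measure with mean current in $F$ uses only steps in $S'$. Subadditivity of entropy over the copies gives the reverse inequality, so
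\begin{equation}\label{eq:face}
\ent=\ent_{S\cap F}\quad\text{on }F.
\end{equation}
If $F$ is an edge, the copies are bi-infinite paths, each with two perfect matchings. Hence $\ent=0$ on the edges and vertices of $\cO$.

\begin{lemma}\label{lem:slope}
Let $s$ lie in the relative interior of an edge of $\cO$, and let $s'\in\cO$ lie outside that edge. Then $\ent((1-t)s+ts')/t\to\infty$ as $t\downarrow0$. In particular $\ent>0$ on $\Int\cO$.
\end{lemma}

\begin{proof}
Write $s=\theta\eta_1+(1-\theta)\eta_2$, where $\eta_1,\eta_2$ are the ends of the edge. By concavity and nonnegativity of $\ent$, it suffices to treat the case in which $s'$ is a third step $\eta_3$. These three steps are not collinear, so their graph is the honeycomb lattice. For edge densities $p_1,p_2,p_3$, its entropy per white vertex is
\[
\frac1\pi\sum_{i=1}^3\mathrm L(\pi p_i),\qquad\mathrm L(x)=-\int_0^x\log(2\sin y)\,dy;
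\]
see \cite{CKP,Ken}. Here $(p_1,p_2,p_3)=((1-t)\theta,(1-t)(1-\theta),t)$. The first two terms sum to $O(t)$ because $\mathrm L(\pi-x)=-\mathrm L(x)$, and the third is asymptotic to $t\log(1/t)$. Finally, a nonnegative concave function that is not identically zero is positive in the interior of its domain.
\end{proof}

\subsection{Chain swapping and strict concavity}

Suppose that $\ent(s)\le\alpha+B\cdot s$ on $\cO$. We call the compact convex set where equality holds a \emph{contact set}.

\begin{lemma}\label{lem:ergodic}
If $s$ is an extreme point of a contact set, then some ergodic $\mu$ has $s(\mu)=s$ and $h(\mu)=\ent(s)$.
\end{lemma}

\begin{proof}
Take any measure attaining $\ent(s)$. Almost every ergodic component $\nu$ satisfies $h(\nu)=\alpha+B\cdot s(\nu)$, so $s(\nu)$ lies in the contact set. These currents average to $s$, so almost all of them equal $s$.
\end{proof}

\begin{thm}\label{thm:concave}
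If $\ent$ is affine on a nondegenerate segment, then that segment lies in an edge of $\cO$.
\end{thm}

The strategy is that of \cite[Section 6]{CSW}: swap the infinite paths of a double dimer configuration, and show that the result cannot be a Gibbs measure.

\begin{proof}
We use induction on $d$, over all step sets. A segment in $\partial\cO$ lies in a proper face, and is covered by \eqref{eq:face} and the inductive hypothesis. (For $d=2$, such a segment already lies in an edge.) So suppose that $\ent$ is affine on a segment whose midpoint is in $\Int\cO$. An affine function $\alpha+B\cdot s$ supporting $\ent$ at that midpoint has a contact set $\mathcal C$ containing the segment.

Some two distinct extreme points $s_1,s_2$ of $\mathcal C$ have their midpoint in $\Int\cO$. Otherwise any two extreme points would span a segment in $\partial\cO$, hence in an edge. Then $\ent$ would vanish at all extreme points, and so on $\mathcal C$, contradicting Lemma~\ref{lem:slope}.

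Put $s=(s_1+s_2)/2$, and let $\mu_1,\mu_2$ be the ergodic measures given by Lemma~\ref{lem:ergodic}. Almost every ergodic component $\mu$ of $\mu_1\times\mu_2$ has marginals $\mu_1,\mu_2$ and entropy $h(\mu_1)+h(\mu_2)=2\alpha+2B\cdot s$. Fix such a $\mu$.

\emph{Step 1: velocities.} For a pair of tilings $(\tau_1,\tau_2)$, let $\eta_i(w)$ be the step of $\tau_i$ at the white vertex $w$. Let $\pi$ be the permutation of the white vertices that follows a $\tau_1$-dimer and then a $\tau_2$-dimer, so that $\pi(w)-w=\eta_1(w)-\eta_2(\pi(w))$.

Under any invariant law on pairs, recentering at $\pi(0)$ is an invertible measure-preserving map, because $\pi$ is a translation-equivariant bijection. By Birkhoff's theorem, almost surely
\begin{equation}\label{eq:vel}
\lim_{j\to+\infty}\pi^j(w)/j=\lim_{j\to-\infty}\pi^j(w)/j=:\vel(w)\qquad\text{for every }w.
\end{equation}
Moreover, for every event $A$ determined by $\vel(0)$,
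\begin{equation}\label{eq:meanvel}
\E[(\eta_1(0)-\eta_2(0))\one_A]=\E[\pi(0)\one_A]=\E[\vel(0)\one_A].
\end{equation}
In particular $\E\vel(0)=s_1-s_2\ne0$ under $\mu$.

\emph{Step 2: swapping.} Sample $(\tau_1,\tau_2)$ from $\mu$. Each orbit with nonzero velocity corresponds to a bi-infinite path in $\tau_1\cup\tau_2$. On each such path, independently and with probability $1/2$, exchange $\tau_1$ and $\tau_2$. This reverses the velocity of the path. Let $\mu'$ be the law of the resulting pair $(\tau_1',\tau_2')$. It is invariant.

We claim that for every $\delta>0$, the restrictions of $\tau_1'$ and $\tau_2'$ to the edges meeting $Q_L$ are $\delta$-close to $s$ with probability tending to $1$. It suffices to show that the average step over $Q_L$ tends to $s$ in probability, and then to subdivide the box. The sum of the steps of $\tau_1'$ over white $w\in Q_L$ is
\[
\sum_w\frac{\eta_1+\eta_2}2+\sum_{w:\,\vel(w)=0}\frac{\eta_1-\eta_2}2+\sum_{O}\pm\sum_{w\in O\cap Q_L}\frac{\eta_1-\eta_2}2 .
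\]
Here $O$ runs over the orbits of nonzero velocity, and the signs are independent and fair.

By the mean ergodic theorem and \eqref{eq:meanvel}, the first two sums, divided by $L^d$, tend to $s$ and $0$. If $O(0)$ denotes the orbit of the origin, the third sum has second moment at most
\[
CL^d\,\E\big[\one_{\{\vel(0)\ne0\}}\,|O(0)\cap[-L,L]^d|\big].
\]
An orbit of nonzero velocity has $O(L)$ points in $[-L,L]^d$. Since $d\ge2$, dominated convergence shows that the second moment is $o(L^{2d})$. The same argument applies to $\tau_2'$. This proves the claim, and shows that both marginals of $\mu'$ have mean current $s$.

The original pair on $Q_L$ can be recovered from the swapped pair on a slightly larger box, together with one bit for each white vertex near the boundary, recording whether its path was swapped. Hence $h(\mu')\ge h(\mu)=2\alpha+2B\cdot s$. On the other hand, every invariant law on pairs satisfies $h-B\cdot\E[\eta_1(0)+\eta_2(0)]\le2\alpha$, by subadditivity. So $\mu'$ is a maximizer as in Theorem~\ref{thm:LR}. Therefore, for $\mu'$-almost every pair, \emph{every finite modification of the pair also satisfies \eqref{eq:vel}}.

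\emph{Step 3: a quantity that finite modifications nearly preserve.} From now on $\pi$ and $\vel$ refer to the swapped pair, and we identify $Q_L$ with its white vertices. Choose a linear functional $\lambda$ with $\beta:=\E[\lambda(\vel(0))_+]>0$. Put
\[
P=\{w:\lambda(\vel(w))>0\},\qquad X_L=\sum_{w\in P\cap Q_L}\lambda(\pi(w)-w).
\]
Then $|X_L|\le CL^d$, and $\E X_L=\beta L^d$ by \eqref{eq:meanvel}.

Call the points of $\pi(Q_L)\setminus Q_L$ \emph{exits} and the points of $Q_L\setminus\pi(Q_L)$ \emph{entries}. Since $\pi(P)=P$,
\begin{equation}\label{eq:exits}
X_L=\sum_{\text{exits }w\in P}\lambda(w)-\sum_{\text{entries }w\in P}\lambda(w).
\end{equation}
An \emph{excursion} is the part of an orbit from an exit to the next entry, when there is one. Let $Y_L$ be the sum over excursions of the distance between their two ends.

Let $\pi''$ come from a finite modification of the pair, with $\pi''=\pi$ outside $Q_L$, and define $P''$ and $X_L''$ from it. The exits, entries and excursions of $\pi''$ are those of $\pi$. An exit that begins no excursion has the same forward orbit under both permutations. An entry that ends no excursion has the same backward orbit under both. By \eqref{eq:vel}, such points belong to $P$ exactly when they belong to $P''$. The two ends of an excursion lie on a common orbit under either permutation. So \eqref{eq:exits} gives
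\begin{equation}\label{eq:XY}
|X_L-X_L''|\le CY_L.
\end{equation}

We next show that $\E Y_L=o(L^d)$. The box is the intersection of $2d$ coordinate half-spaces. Let $\mathbb H$ be one of them, and let $w\notin\mathbb H$ be within a fixed distance of it. Consider the event that the forward orbit of $w$ reaches $\mathbb H$, but only after more than $M$ steps. By invariance, its probability is at most some $\gamma(M)$ that tends to $0$ as $M\to\infty$.

An exit at distance more than $CM$ from the $(d-2)$-dimensional faces of the box lies outside exactly one half-space. If the event above fails for this exit, then its orbit either returns to $Q_L$ within $M$ steps or never returns. There are $O(L^{d-1})$ possible exits, and the two ends of any excursion are within $CL$ of each other. Hence
\[
\E Y_L\le CML^{d-1}+CL\big(\gamma(M)L^{d-1}+ML^{d-2}\big).
\]
Letting $L\to\infty$ and then $M\to\infty$ gives $\E Y_L=o(L^d)$.

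\emph{Step 4: the contradiction.} Fix $\eps>0$. By Step 2, with probability tending to $1$ we may apply Corollary~\ref{cor:box} with $\omega$ and $\psi$ the restrictions of $\tau_1'$ and $\tau_2'$. Write the resulting fractional tiling as a convex combination of free-boundary tilings. One of them omits at most $\eps L^d$ of the dimers of $\tau_2'$ that meet the box. It extends to a tiling $\tau_1''$ of $\Gamma$ that differs from $\tau_1'$ only on edges contained in the box.

The permutation $\pi''$ of $(\tau_1'',\tau_2')$ agrees with $\pi$ outside $Q_L$, and fixes all but $\eps L^d$ points of $Q_L$. Thus $X_L''\le C\eps L^d$. Taking expectations and using \eqref{eq:XY}, we get $\beta L^d\le C\eps L^d+o(L^d)$. This is false for small $\eps$.
\end{proof}

\subsection{Counting tilings of a box}

\begin{prop}\label{prop:count}
Let $\eps>0$.
\begin{enumerate}
\item[(a)] Let $s\in\Int\cO$ and $\delta>0$. For large $L$, at least $\exp(L^d(\ent(s)-\eps))$ free-boundary tilings of $Q_L$ are $\delta$-close to $s$.
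\item[(b)] There is $\delta>0$ such that the following holds for large $L$ and all $s\in\cO$. At most $\exp(L^d(\ent(s)+\eps))$ free-boundary tilings of $Q_L$ have average step, over the white vertices of $Q_L$, within $\delta$ of $s$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By Theorem~\ref{thm:concave}, $\{s\}$ is a contact set, so Lemma~\ref{lem:ergodic} gives an ergodic $\mu$ attaining $\ent(s)$. The restriction of a sample to the edges meeting $Q_L$ has Shannon entropy at least $L^d\ent(s)$, and takes at most $e^{CL^d}$ values. By the mean ergodic theorem it is $\delta$-close to $s$ with probability $1-o(1)$. If $N$ tilings are $\delta$-close to $s$, then its entropy is at most $\log N+o(L^d)$.

(b) Otherwise, by compactness and the continuity of $\ent$, there are $s\in\cO$ and $L\to\infty$ with families of at least $\exp(L^d(\ent(s)+\eps/2))$ tilings whose average steps tend to $s$. A tiling is determined by its steps at the white vertices of $Q_L$, up to $e^{O(L^{d-1})}$ choices. Fill the translates of $Q_L$ by $L\Z^d$ with independent uniform samples from these step patterns, and translate the result uniformly at random. This gives an invariant measure on $S^{\Z^d}$ with entropy at least $\ent(s)+\eps/2-o(1)$. Any weak limit is supported on $\Omega$ and has mean current $s$. This contradicts the upper semicontinuity of $h$.
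\end{proof}

\section{Forced faces and properties of Ent}\label{sec:forced}

Strict concavity shows that two maximizers can differ only where both take values in one edge of $\cO$. The goal of this section is to rule this out. Throughout, $\cO$ counts as one of its own faces.

\subsection{Statement of the conservation law}

\begin{lemma}\label{lem:face}
There is $f\in AF(R,b)$ with the following property. If $F(x)$ is the smallest face containing $f(x)$, then every $g\in AF(R,b)$ satisfies $g(x)\in F(x)$ for almost every $x\in U$.
\end{lemma}

\begin{proof}
Let $g_1,g_2,\dots$ be dense in $AF(R,b)$ for the $L^1$ norm, and put $f=\sum_j2^{-j}g_j$. A face containing $f(x)$ contains every $g_j(x)$. Each $g$ is an almost everywhere limit of a subsequence of the $g_j$.
\end{proof}

Put $U_F=\{x\in U:F(x)=F\}$. Up to null sets, these sets depend only on $(R,b)$. The pair $(R,b)$ is \emph{slab-free} if $U_F$ is null for every proper face $F$ of dimension at least two.

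\begin{thm}[conservation law]\label{thm:conserve}
For all $g,g'\in AF(R,b)$ and every face $F$, the field $(g-g')\one_{U_F}$ is divergence-free in $U$.
\end{thm}

\subsection{Dual potentials and proof of the conservation law}

Replace $f$ by $\frac12f+\frac14(g+g')$, which does not change $F(x)$, and put $q=(g-g')/4$. Then $f\pm q$ takes values in $\cO$. For each face $F$, fix a point $c_F$ in its relative interior. Also fix an affine function $\ell_F$ that is nonnegative on $\cO$ and vanishes there exactly on $F$.

\begin{lemma}\label{lem:dual}
For every $\delta>0$ there are $\phi\in C_c^\infty(\R^d)$ and $r:U\to[0,\infty)$ with $\int_Ur\le\delta$ such that
\begin{equation}\label{eq:dual}
(f(x)-s)\cdot\nabla\phi(x)\ge\ell_{F(x)}(s)-r(x)\qquad\text{for all }x\in U,\ s\in\cO.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the weak-$*$ compact convex set of all measurable maps $\hat g:U\to\cO$, and define
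\[
\Phi(\hat g,\phi)=\int_U\ell_{F(x)}(\hat g(x))\,dx+\int_U(\hat g-f)\cdot\nabla\phi .
\]
This is affine in each variable and continuous in $\hat g$. Its infimum over $\phi$ is $-\infty$ unless $\hat g\in AF(R,b)$. In that case the infimum is $0$, by Lemma~\ref{lem:face}. By the minimax theorem \cite{Sio},
\[
\inf_\phi\max_{\hat g\in\mathcal G}\Phi=\max_{\hat g\in\mathcal G}\inf_\phi\Phi=0.
\]
For given $\phi$, the maximum over $\hat g$ equals $\int_Ur$, where
\[
r(x)=\max_{s\in\cO}\big[\ell_{F(x)}(s)+(s-f(x))\cdot\nabla\phi(x)\big].
\]
Taking $s=f(x)$ shows that $r\ge0$.
\end{proof}

Let $\eps>0$, and take $\phi$ and $r$ from Lemma~\ref{lem:dual} with $\delta=\eps^3$. We have no bound on $\nabla\phi$, and none will be used. Fix a smooth $\beta:\R\to[-2,2]$ with $0\le\beta'\le1$ and $\beta(t)=t$ for $|t|\le1$. For $a\in\R^d$ define
\[
u_a(x)=\beta\Big(\frac{\phi(x+a)-\phi(x)}{\eps^2}\Big),\qquad m_a(x)=\frac1{\eps^2}\,\beta'\Big(\frac{\phi(x+a)-\phi(x)}{\eps^2}\Big).
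\]
When $x$ and $x+a$ lie in $U$, also define
\[
\Delta_a(x)=(f(x+a)-f(x))\cdot\nabla\phi(x+a)+r(x+a).
\]
Applying \eqref{eq:dual} at the point $x+a$, with $s=f(x)+\xi$, gives
\begin{equation}\label{eq:dom}
\xi\cdot\nabla\phi(x+a)\le\Delta_a(x)\qquad\text{whenever }f(x)+\xi\in\cO.
\end{equation}
In particular $\Delta_a\ge0$. Note also that $\Delta_0=r$.

The first lemma says that $u_a$ is almost constant along $q$.

\begin{lemma}\label{lem:energy}
Fix a nonnegative $\chi\in C_c^\infty(U)$ and $M>0$. As $\eps\to0$, uniformly over $|a|\le M\eps$,
\[
\int\chi\,m_a\Delta_a\to0\qquad\text{and}\qquad\int\chi\,|q\cdot\nabla u_a|\to0.
\]
\end{lemma}

\begin{proof}
Write $f_a=f(\cdot+a)$. By \eqref{eq:dual} at $x$, with $s=f_a(x)$, we have $(f-f_a)\cdot\nabla\phi\ge-r$. Since $\nabla u_a=m_a(\nabla\phi(\cdot+a)-\nabla\phi)$, it follows that
\[
(f_a-f)\cdot\nabla u_a\ge m_a\big(\Delta_a-r(\cdot+a)-r\big).
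\]
For small $\eps$, the field $f_a-f$ is divergence-free near $\supp\chi$. Integrate by parts, and use $|u_a|\le2$ and $m_a\le\eps^{-2}$:
\[
\int\chi\,m_a\Delta_a\le-\int u_a\,\nabla\chi\cdot(f_a-f)+2\eps\|\chi\|_\infty\le2\|\nabla\chi\|_\infty\|f_a-f\|_{L^1}+2\eps\|\chi\|_\infty .
\]
This tends to zero, because translation is continuous in $L^1$.

Next apply \eqref{eq:dom} with $\xi=\pm q(x)$, both for $a$ and for $0$. This gives $|q\cdot\nabla u_a|\le m_a(\Delta_a+r)$, and the second limit follows.
\end{proof}

The second lemma says that the functions $u_a$ distinguish the sets $U_F$.

\begin{lemma}\label{lem:separate}
Let $F$ and $G$ be faces with $G\not\subset F$, and put $\xi=c_G-c_F$. As $\eps\to0$, the measures of the sets
\[
\{x\in U_F:u_{\eps\xi}(x)>-\tfrac23\}\qquad\text{and}\qquad\{x\in U_G:u_{\eps\xi}(x)<-\tfrac13\}
\]
tend to zero.
\end{lemma}

\begin{proof}
For $\kappa\in(0,1)$, let $A$ be the set of $x\in U_F$ with $\dist(x,\partial U)\ge\kappa$ and $f(x)\in(1-\kappa)F+\kappa c_F$. Since $f(x)$ lies in the relative interior of $F$ for $x\in U_F$, these sets increase to $U_F$ as $\kappa\downarrow0$. So for the first statement it suffices to work on one of them.

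For $x\in A$ we have $f(x)+\kappa\xi\in(1-\kappa)F+\kappa c_G\subset\cO$. Hence \eqref{eq:dom} gives
\[
\frac d{dt}u_{t\xi}(x)=m_{t\xi}(x)\,\xi\cdot\nabla\phi(x+t\xi)\le\frac1\kappa\,m_{t\xi}(x)\Delta_{t\xi}(x).
\]
Let $W(x)$ be the total upward variation of $t\mapsto u_{t\xi}(x)$ on $[0,\eps]$. By Lemma~\ref{lem:energy}, $\int_AW\to0$.

The same reasoning applies on the corresponding subsets of $U_G$, where $f(x)-\kappa\xi\in\cO$. There the total \emph{downward} variation tends to zero in $L^1$. Since $u_0=0$, this proves the second statement.

For the first statement we need a strict decrease. The number $\gamma=\ell_F(c_G)$ is positive because $G\not\subset F$. By \eqref{eq:dual} with $s=f(x)+\kappa\xi$, we have $\xi\cdot\nabla\phi\le-\gamma+r/\kappa$ on $A$. Thus the set
\[
A'=\{y\in A:\xi\cdot\nabla\phi(y)\le-\gamma/2\}
\]
satisfies $|A\setminus A'|\to0$. Also $\sup_{0\le t\le\eps}|A\setminus(A-t\xi)|\to0$, since $A$ does not depend on $\eps$. By Fubini's theorem and Markov's inequality, every $x\in A$ outside a set of measure $o(1)$ has the following two properties:
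\begin{itemize}
\item $W(x)<\frac13$;
\item $x+t\xi\in A'$ for a set of $t\in[0,\eps]$ of measure at least $\eps/2$.
\end{itemize}

Take such an $x$, and suppose that $u_{\eps\xi}(x)>-\frac23$. The first property gives $-1<u_{t\xi}(x)<\frac13$ for all $t\in[0,\eps]$. So $m_{t\xi}(x)=\eps^{-2}$ throughout. The second property then gives
\[
u_{\eps\xi}(x)\le W(x)-\eps^{-2}\cdot\frac\gamma2\cdot\frac\eps2<\frac13-\frac\gamma{4\eps}.
\]
For small $\eps$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conserve}]
Let $G\ne F$ be a face. At least one of $F$ and $G$ is not contained in the other, so Lemma~\ref{lem:separate} applies to the pair in some order. Compose the function $u_{\eps\xi}$ it provides with a fixed smooth step function. This gives a smooth $\Theta_G:\R^d\to[0,1]$ that tends in measure to $1$ on $U_F$ and to $0$ on $U_G$.

Put $\Theta=\prod_{G\ne F}\Theta_G$. Then $\Theta\to\one_{U_F}$ in $L^1(U)$. By Lemma~\ref{lem:energy} and the product rule, $q\cdot\nabla\Theta\to0$ in $L^1_{\rm loc}(U)$. Hence for $\varphi\in C_c^\infty(U)$,
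\[
\int_{U_F}q\cdot\nabla\varphi=\lim_{\eps\to0}\int\Theta\,q\cdot\nabla\varphi=-\lim_{\eps\to0}\int\varphi\,q\cdot\nabla\Theta=0.\qedhere
\]
\end{proof}

\subsection{Forced edges}

So far this section has not used the regularity of $\partial U$. It enters in the next proof.

\begin{cor}\label{cor:edges}
If $F$ is a vertex or an edge of $\cO$, then any two flows in $AF(R,b)$ agree almost everywhere on $U_F$.
\end{cor}

\begin{proof}
For a vertex this is Lemma~\ref{lem:face}. Let $F$ be an edge with unit direction $\xi$, and let $q$ be the difference of the two flows. Then $q\one_{U_F}=\lambda\xi$ for a bounded scalar function $\lambda$. Use orthogonal coordinates $(z,t)$ in which $\xi$ is the $t$ direction. Theorem~\ref{thm:conserve} says that $\partial_t\lambda=0$ in $U$.

Suppose that $\lambda$ is not zero almost everywhere. Choose an open cylinder in $U$, parallel to $\xi$, on which $\lambda=\lambda_0(z)$ with $\lambda_0$ not zero almost everywhere. Let $U'$ be the union of the maximal segments in $U$ that are parallel to $\xi$ and meet the cylinder. Then $\lambda=\lambda_0(z)$ almost everywhere on $U'$.

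Call a point of $\partial U$ \emph{bad} if it lies in $Z$, if the boundary graph is not differentiable there, or if $\xi$ is tangent to the boundary there. By Rademacher's theorem and the area formula, the bad points project to a null set of values of $z$. Choose $z_0$ in the base of the cylinder and outside this null set, such that $z_0$ is a Lebesgue point of $\lambda_0$ and $\lambda_0(z_0)\ne0$. Let $y\in\partial U$ be the upper end of the segment of $U'$ above $z_0$. Let $\nu$ be the outer normal at $y$, so that $\nu\cdot\xi>0$.

The dilations of $U$ about $y$ converge in $L^1_{\rm loc}$ to the half-space $\mathbb H=\{x\cdot\nu<0\}$. The same is true of $U'$. Indeed, for each small $\iota>0$, the cone $\{(x-y)\cdot\nu<-\iota|x-y|\}$ lies in $U$ near $y$, and is preserved by moving in the direction $-\xi$. The part of the segment above $z_0$ between the cylinder and any small neighborhood of $y$ is a compact subset of $U$. So all points of the cone close enough to $y$ belong to $U'$.

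Where $\lambda\ne0$ we have $q=\lambda\xi$. Since $q$ is bounded and $\lambda_0(z_0)\ne0$, there is therefore a constant $C'$ with
\[
|q-\lambda_0(z_0)\xi|\le C'|\lambda_0(z)-\lambda_0(z_0)|\qquad\text{almost everywhere on }U'.
\]
It follows that $q(y+\rho\,\cdot)\to\lambda_0(z_0)\,\xi\,\one_{\mathbb H}$ in $L^1_{\rm loc}$ as $\rho\to0$. The field $q$ is divergence-free on all of $\R^d$, but this limit is not, because $\xi\cdot\nu\ne0$. This is a contradiction.
\end{proof}

\subsection{Uniqueness of the maximizer}

\begin{thm}\label{thm:unique}
For every almost Lipschitz region $R$ and every $b$ with $AF(R,b)\ne\emptyset$, the functional $\Ent$ has exactly one maximizer in $AF(R,b)$.
\end{thm}

\begin{proof}
A maximizer exists by compactness and upper semicontinuity. Let $g_1$ and $g_2$ be maximizers. Their midpoint $g$ is also a maximizer, and $\ent$ is affine on the segment $[g_1(x),g_2(x)]$ for almost every $x$. By Theorem~\ref{thm:concave}, for almost every $x$ in $A=\{g_1\ne g_2\}$, the point $g(x)$ lies in the relative interior of an edge $\mathfrak e(x)$.

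Let $f$ be as in Lemma~\ref{lem:face}. By concavity, the quotients
\[
t^{-1}\big[\ent((1-t)g+tf)-\ent(g)\big]
\]
are bounded below by $-\max\ent$. By Lemma~\ref{lem:slope}, they tend to $+\infty$ as $t\downarrow0$ at almost every $x\in A$ with $f(x)\notin\mathfrak e(x)$. Their integrals are nonpositive, because $g$ is a maximizer. Fatou's lemma therefore shows that $f(x)\in\mathfrak e(x)$ for almost every $x\in A$. So $F(x)$ is an edge or a vertex almost everywhere on $A$, and $A$ is null by Corollary~\ref{cor:edges}.
\end{proof}

\begin{rem}
Uniqueness fails if slits are allowed in $U$. On the cubic lattice, let $\phi=|x_1|+|x_2|$ and
\[
U=\{1<\phi<2,\ x_1x_2\ne0\}\times(0,1)^{d-2}.
\]
Put $g=\frac12\nabla\phi\,\one_U$ and $q=(-\partial_2\phi,\partial_1\phi,0,\dots,0)\one_U$. The flows $g+tq$ with $|t|\le\frac12$ all have the same boundary value. Every flow $g'$ with that boundary value satisfies $\int_Ug'\cdot\nabla\phi=|U|$, and so takes values in the edges of $\cO$. Hence $\Ent$ is identically zero on a set containing more than one flow.
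\end{rem}

\section{Large deviation principles}\label{sec:ldp}

We now state the two LDPs precisely and reduce them to local lower and upper bounds on the number of tilings. The lower bound uses the patching theorem twice, first on the whole region and then on small boxes.

\subsection{Statement and set up}

Fix an almost Lipschitz region $R$, a boundary value $b$ with $AF(R,b)\ne\emptyset$, and a discretization $(V_n)$. Let $I_b$ be as in Theorem~\ref{thm:main}. It is lower semicontinuous and has compact sublevel sets. We say that measures $\rho_n$ on flows \emph{satisfy the LDP with rate $I_b$} if, for every Borel set $A$,
\[
-\inf_{A^\circ}I_b\le\liminf_{n\to\infty}n^{-d}\log\rho_n(A)\le\limsup_{n\to\infty}n^{-d}\log\rho_n(A)\le-\inf_{\overline A}I_b .
\]

\begin{thm}[soft boundary large deviation principle]\label{thm:sb}
There is a sequence $\theta_n^*\to0$ with the following property. Let $\theta_n\ge\theta_n^*$ with $\theta_n\to0$. Let $\tau$ be uniform among the free-boundary tilings of $V_n$ with $\|\partial f_\tau-b\|_*\le\theta_n$. Then the laws of $f_\tau$ satisfy the LDP with rate $I_b$.
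\end{thm}

By \eqref{eq:taylor}, all tilings of $V_n$ have the same boundary value up to $O(1/n)$. So it makes sense to say that tileable sets $V_n$ have boundary values converging to $b$.

\begin{thm}[hard boundary large deviation principle]\label{thm:hb}
Suppose that $(R,b)$ is slab-free, and that the sets $V_n$ are tileable with boundary values converging to $b$. Let $\tau$ be a uniform tiling of $V_n$. Then the laws of $f_\tau$ satisfy the LDP with rate $I_b$.
\end{thm}

The proof also shows that, in both theorems, the number of tilings is $\exp(n^d(\Ent(g_{\max})+o(1)))$, where $g_{\max}$ is the maximizer from Theorem~\ref{thm:unique}. Since $I_b$ is good and vanishes only at $g_{\max}$, we obtain a limit shape.

\begin{cor}
In the setting of either theorem, for every $\eps>0$ there is $c>0$ such that $\mathbb P(d_W(f_\tau,g_{\max})\ge\eps)\le e^{-cn^d}$ for all large $n$.
\end{cor}

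\begin{rem}
The free-boundary tilings of \cite{CSW} correspond to letting $V_n$ be the vertices whose cubes meet $R$. The tiling flow used there differs from ours by $o(1)$ in $d_W$, uniformly in $\tau$, and the speed and rate function are rescaled by the volume of $R$. Boundary values are compared there by a Wasserstein distance between traces on $\partial R$. Our proof uses only one property of $\|\partial f_\tau-b\|_*$: along a sequence of tilings with $n\to\infty$, it tends to zero if and only if $d_W(f_\tau,AF(R,b))$ does. The trace distance has this property by \cite[Section 7.5]{CSW}, so it may be used instead.
\end{rem}

\subsection{Existence of tiling approximations}

The next proposition is what removes the hypothesis that $b$ extends outside $R$.

\begin{prop}\label{prop:exist}
For every $g\in AF(R)$ there are fractional tilings $\omega^n$ of $V_n$ with $\partial f_{\omega^n}\to\partial g$.
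\end{prop}

\begin{proof}
Fix $\eps>0$. We first smooth $g$ across the boundary, at the cost of a small divergence. Choose finitely many smooth functions $\varphi_j\ge0$ with $\sum_j\varphi_j\le1$, and with equality near $R\cap\supp\zeta_\eps$. We may take each to be supported in $U$ or in a Lipschitz chart. There are then vectors $\xi_j$ such that $(R\cap\supp\varphi_j)+t\xi_j\subset U$ for small $t>0$.

Let $g_j$ be a mollification of $g(\cdot+t\xi_j)$, at a scale less than $t$ and so small that $g_j$ is divergence-free near $R\cap\supp\varphi_j$. The field
\[
\tilde g=(1-\eps)\,\zeta_\eps\sum_j\varphi_jg_j
\]
is smooth on $\R^d$ and takes values in $(1-\eps)\cO$. On $R$ its divergence is $(1-\eps)\sum_j\nabla(\zeta_\eps\varphi_j)\cdot g_j$. As $t\to0$, this tends to $(1-\eps)\nabla\zeta_\eps\cdot g$ in $L^1(R)$. By \eqref{eq:cutoffs}, we may therefore choose $t$ so that
\[
\int_R|\dv\tilde g|+\int_R|\tilde g-g|\le\iota(\eps),\qquad\text{where }\iota(\eps)\to0\text{ as }\eps\to0.
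\]

We now discretize $\tilde g$ and remove the divergence. Let $V_n'$ consist of $V_n$ and its neighbors. Put $k=\psi[\tilde g]-\bar\omega$ on the edges meeting $V_n'$, and $k=0$ elsewhere. Then $f_k\to\tilde g\one_R$, and \eqref{eq:disc} gives
\[
\sum_{v\in V_n'}|k(v)|\le(\iota(\eps)+o(1))\,n^{d-1}.
\]
View $k$ as a network flow, positive from white to black. Decompose it without cancellation into weighted cycles and weighted paths from sources to sinks. Delete the paths with an end in $V_n'$, and call the result $k'$.

Then $k'(v)=0$ on $V_n'$, and each $k'_e$ lies between $0$ and $k_e$. So $\bar\omega+k'$ is nonnegative and has vertex sums $1$ on $V_n'$. Its restriction $\omega^n$ to the edges meeting $V_n$ is therefore a fractional tiling of $V_n$.

The deleted paths have total weight at most $(\iota(\eps)+o(1))n^{d-1}$. Hence \eqref{eq:taylor} gives $\|\partial f_{k'}-\partial f_k\|_*\le C\iota(\eps)+o(1)$. The measures $f_{\omega^n}$ and $f_{k'}$ differ only in a shrinking neighborhood of $\partial U$, so $d_W(f_{\omega^n},f_{k'})\to0$. Thus $\limsup_n\|\partial f_{\omega^n}-\partial g\|_*\le C\iota(\eps)$, and a diagonal argument completes the proof.
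\end{proof}

\subsection{Lower bounds}

\begin{thm}\label{thm:lower}
Suppose that we are in one of the following two cases.
\begin{enumerate}
\item[(a)] $\cT_n$ is the set of free-boundary tilings of $V_n$, and $g\in AF(R)$.
\item[(b)] The hypotheses of Theorem~\ref{thm:hb} hold, $\cT_n$ is the set of tilings of $V_n$, and $g\in AF(R,b)$.
\end{enumerate}
Then for every $\delta>0$,
\[
\liminf_{n\to\infty}n^{-d}\log\#\{\tau\in\cT_n:d_W(f_\tau,g)<\delta\}\ge\Ent(g).
\]
\end{thm}

\begin{proof}
Since $\Ent$ is $L^1$-continuous, we may perturb $g$ slightly. In case (a), replace $g$ by $(1-t)g$ for small $t>0$, and let $b$ denote the boundary value of this new flow. In case (b), replace $g$ by $(1-t)g+tf$, with $f$ as in Lemma~\ref{lem:face}. In both cases $g\in\Int\cO$ almost everywhere on $U_\cO$, so $U_\cO\subset U_b$ up to a null set. Also $\Ent(g)=\int_{U_\cO}\ent(g)$. In case (a) this holds because $U\setminus U_\cO$ is null, and in case (b) because $\ent$ vanishes on edges.

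There are fractional tilings $\omega^n$ in the convex hull of $\cT_n$ with $\partial f_{\omega^n}\to b$. In case (a) they come from Proposition~\ref{prop:exist}, and in case (b) any tilings of $V_n$ will do. Apply Theorem~\ref{thm:patch} with an approximate tiling converging to $g$. We may then assume that $f_{\omega^n}\to g$ on $U_b$.

Fix a small $\eps>0$. By the Lebesgue differentiation and Vitali covering theorems, there are finitely many disjoint closed cubes $C_j\subset U_b$, with sides $r_j\le\eps$, and points $s_j\in\Int\cO$, with the following properties. The cubes cover $U_\cO$ up to measure $\eps$. With $\delta_j=\delta(s_j,\eps)$ as in Corollary~\ref{cor:box},
\[
\int_{C_j}|g-s_j|\le\tfrac12\delta_jr_j^d,\qquad\int_{C_j}|\ent(g)-\ent(s_j)|\le\eps r_j^d.
\]
Let $Q^j$ be a box in $\Gamma_n$ approximating $C_j$, with $L_j\sim r_jn$ lattice units on each side. For large $n$, the restriction of $\omega^n$ to the edges meeting $Q^j$ is $\delta_j$-close to $s_j$.

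For each $j$, choose a free-boundary tiling $M_j$ of $Q^j$ that is $\delta_j$-close to $s_j$, and put $M=\bigcup_jM_j$. By Proposition~\ref{prop:count}(a), the number of choices for $M$ is at least $\exp(n^d(\Ent(g)-C\eps))$. Apply Corollary~\ref{cor:box} in each box. This gives a point $\tilde\omega$ in the convex hull of $\cT_n$ with $\sum_{e\in M}(1-\tilde\omega_e)\le C\eps n^d$. Hence some $\tau(M)\in\cT_n$ satisfies
\[
|M\setminus\tau(M)|\le C\eps n^d.
\]
The matching $M$ is determined by $\tau(M)$ and $M\setminus\tau(M)$. So each tiling arises from at most $\exp(C\eps\log(1/\eps)\,n^d)$ choices of $M$.

It remains to locate the flows of these tilings. Let $g'$ be a subsequential limit of $f_{\tau(M)}$, for arbitrary choices of $M$ at each scale. On $\bigcup_jC_j$, the flows $g'$ and $g$ are within distance $C\eps$, by construction. The rest of $U_\cO$ has measure at most $\eps$. Almost everywhere outside $U_\cO$ we have $g'=g$. In case (a) this is vacuous, and in case (b) it follows from Corollary~\ref{cor:edges}, since $g'\in AF(R,b)$.

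Thus $d_W(g',g)\le C\eps$. If $C\eps<\delta$, then for large $n$ every $f_{\tau(M)}$ is within $\delta$ of $g$. Letting $\eps\to0$ proves the theorem.
\end{proof}

\subsection{Upper bounds}

\begin{thm}\label{thm:upper}
Let $\cT_n$ be the set of free-boundary tilings of $V_n$. For every $g\in AF(R)$,
\[
\lim_{\delta\to0}\limsup_{n\to\infty}n^{-d}\log\#\{\tau\in\cT_n:d_W(f_\tau,g)<\delta\}\le\Ent(g).
\]
\end{thm}

\begin{proof}
Fix $\eps,r>0$. Let $C_j$ be the closed cubes of the grid $r\Z^d$ that lie in $U$, and let $s_j$ be the average of $g$ over $C_j$. Approximate the $C_j$ by disjoint boxes in $\Gamma_n$. If $\delta$ is small and $n$ is large, then a tiling with $d_W(f_\tau,g)<\delta$ has average step as close as we like to $s_j$ on the $j$th box. Apply Proposition~\ref{prop:count}(b) in each box, and allow $|S|$ choices at every remaining vertex of $V_n$. This bounds the left side of the inequality by
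\[
\sum_jr^d(\ent(s_j)+\eps)+C\,\big|U\setminus\textstyle\bigcup_jC_j\big|.
\]
As $r\to0$, the function equal to $s_j$ on $C_j$ converges to $g$ in $L^1$. Since $\ent$ is continuous, the bound tends to $\Ent(g)+\eps|U|$. Now let $\eps\to0$.
\end{proof}

\subsection{Proofs of the large deviation principles}

\begin{proof}[Proof of Theorems \ref{thm:sb} and \ref{thm:hb}]
We first choose the thresholds. Let $g_1,g_2,\dots$ be $L^1$-dense in $AF(R,b)$. By Theorem~\ref{thm:lower}(a), there are $n_1<n_2<\cdots$ such that for $n\ge n_k$ and $j\le k$, at least $\exp(n^d(\Ent(g_j)-1/k))$ free-boundary tilings satisfy $d_W(f_\tau,g_j)<1/k$.

For $n_k\le n<n_{k+1}$, let $\theta_n^*$ be the largest value of $\|\partial f_\tau-b\|_*$ among the tilings with $d_W(f_\tau,AF(R,b))<1/k$. Then $\theta_n^*\to0$. If $\theta_n\ge\theta_n^*$, all the tilings just counted satisfy the soft constraint.

In either theorem, let $N_n(g,\delta)$ be the number of allowed tilings with $d_W(f_\tau,g)<\delta$. For $g\in AF(R,b)$,
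\[
\lim_{\delta\to0}\liminf_{n\to\infty}n^{-d}\log N_n(g,\delta)=\lim_{\delta\to0}\limsup_{n\to\infty}n^{-d}\log N_n(g,\delta)=\Ent(g).
\]
The upper bound is Theorem~\ref{thm:upper}. In the hard case, the lower bound is Theorem~\ref{thm:lower}(b). In the soft case, it follows from the choice of $\theta_n^*$ and the $L^1$-continuity of $\Ent$.

For $g\notin AF(R,b)$, we have $N_n(g,\delta)=0$ when $\delta$ is small and $n$ is large. This is because every limit of allowed flows lies in the compact set $AF(R,b)$.

All the flows lie in one compact metric space. Covering a closed set by finitely many small balls therefore turns these local estimates into the upper bound for that set, and a single ball gives the lower bound for an open set; compare \cite[Theorem 4.1.11]{DZ}. Applied to the whole space, the two bounds show that the total number of allowed tilings is $\exp(n^d(\max_{AF(R,b)}\Ent+o(1)))$. Dividing by this number gives the LDP.
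\end{proof}

\section{Open problems}\label{sec:open}

When $(R,b)$ is not slab-free, the number of tilings can depend on microscopic features of $V_n$ \cite[Example 8.2.6]{CSW}. Theorem~\ref{thm:conserve} suggests that this dependence is confined to the sets $U_F$ with $F$ a proper face.

\begin{problem}
For arbitrary $b$ and arbitrary hard boundary conditions converging to $b$, does the restriction of $f_\tau$ to $U_\cO$ converge to the restriction of $g_{\max}$?
\end{problem}

\begin{problem}
Is the hard boundary LDP violated by some discretization whenever $(R,b)$ is not slab-free?
\end{problem}

Our proof of Theorem~\ref{thm:concave} is by contradiction, and gives no modulus of concavity.

\begin{problem}
For $d\ge3$, is $\ent$ strongly concave on compact subsets of $\Int\cO$?
\end{problem}

\end{document}
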